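\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{\large\bf Genericity of mode-locking for smooth circle maps\\ forced by several frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

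\begin{abstract}
We prove that mode-locking is open and dense in the $C^r$-topology, for every $1\le r\le\infty$, among circle diffeomorphisms forced by a Diophantine translation of $\T^d$ with $d\ge2$. The frequency vector stays fixed, and there is no assumption on the size of the forcing or on Lyapunov exponents. It follows that the rotation number of a generic smooth twist family is a devil's staircase. The known results on analytic Schr\"odinger operators with several frequencies had pointed to the opposite answer.
\end{abstract}

\section{Introduction}

A circle diffeomorphism with a hyperbolic periodic orbit keeps its rotation number under small perturbations. This is the simplest instance of \emph{mode-locking}. Such maps are dense in every $C^r$-topology. Hence along a generic monotone family the rotation number is a \emph{devil's staircase}: it is continuous, non-decreasing, non-constant, and locally constant on an open and dense set.

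We study the same question under quasiperiodic forcing. Let $\T=\R/\Z$, let $\omega\in\T^d$ define a minimal translation, and consider skew products homotopic to the identity,
\begin{equation}\label{e.skew}
\T^d\times\T\to\T^d\times\T,\qquad(\theta,x)\mapsto(\theta+\omega,F_\theta(x)).
\end{equation}
We work with lifts. Thus $\cF^r$ denotes the space of $C^r$-functions $F:\T^d\times\R\to\R$ with $F_\theta(x+1)=F_\theta(x)+1$ and $\partial_xF>0$, with the $C^r$-topology in all variables. The \emph{fibred rotation number}
\[
\rho(F)=\lim_{n\to\infty}\big(F_{\theta+(n-1)\omega}\circ\dots\circ F_\theta(x)-x\big)/n
\]
exists uniformly in $(\theta,x)$, does not depend on this point, and is continuous and monotone in $F$ \cite{H}.

\begin{definition}
$F$ is \emph{mode-locked} if $\rho$ is constant on a $C^0$-neighbourhood of $F$.
\end{definition}

For $d=1$ this is equivalent to the existence of a trapping annulus for some iterate \cite{BJ}.

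Most of what is known concerns projective actions of $\mathrm{SL}(2,\R)$-cocycles. There mode-locking means uniform hyperbolicity, and for Schr\"odinger cocycles a devil's staircase means Cantor spectrum. In the $C^0$-topology both are generic for all $d$ \cite{ABD1,ABD2}. In higher regularity the picture depends on the number of frequencies. For $d=1$, after \cite{AJ,GS,HSY} and many other works, Wang and Xu \cite{WX} have shown that uniform hyperbolicity is dense among smooth and analytic cocycles homotopic to the identity. Stable and unstable directions then cross at finitely many phases, and these crossings are cancelled in pairs. For $d\ge2$ the crossings form hypersurfaces, and a resonance between two of them only affects a neighbourhood of their intersection. Accordingly, Chulaevsky and Sinai \cite{CS} conjectured that with two frequencies the spectrum can be an interval for generic large smooth potentials. Goldstein, Schlag and Voda \cite{GSV} proved this for a large class of analytic potentials and Diophantine $\omega$.

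For nonlinear fibre maps, genericity of mode-locking was first established by Wang, Zhou and J\"ager \cite{WZJ}, in the $C^0$-topology and for one Baire generic frequency. Zhang \cite{Z} extended this to all minimal translations and to more general bases. Smooth and analytic results are available in particular regimes \cite{WJ,KWYZ}. The strongest global statement that we know allows smoothness along the fibres only. We shall use the following case of it.

\begin{thm}[Wang and Zhang \cite{WZ}]\label{t.WZ}
For every minimal translation of $\T^d$, every $F\in\cF^1$ and every $\eta>0$ there is a mode-locked $G$, with $\theta\mapsto G_\theta$ continuous in the $C^1$-topology, such that $\sup_\theta\|F_\theta-G_\theta\|_{C^1}<\eta$.
\end{thm}

Whether mode-locking is generic when derivatives in $\theta$ are taken into account is asked in \cite[Question 1.3]{WZ}, already for the $C^1$-topology. For several frequencies, it is remarked in \cite[Section 1.1]{Z} that \cite{CS,GSV} hint at a negative answer. Our main result says that the answer is positive. Recall that $\omega$ is \emph{Diophantine} if $\dist(j\cdot\omega,\Z)\ge c|j|^{-C}$ for some $c,C>0$ and all $j\in\Z^d\setminus\{0\}$. This holds for almost every $\omega$.

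\begin{thm}\label{t.main}
Let $d\ge2$, let $\omega\in\T^d$ be Diophantine and let $1\le r\le\infty$. Then the mode-locked maps form an open and dense subset of $\cF^r$.
\end{thm}

As far as we know, no global density result of this kind was available for $d\ge2$, even with $r=1$. There is no conflict with \cite{GSV}, since our perturbations use bump functions and tangencies of very high order. The proof does not cover the analytic topology or Liouvillean frequencies. It does not cover $d=1$ either, because it exploits the fact that the crossings form a set of positive dimension.

We now pass to parameter families. Let $\cP^r$ be the space of families $(F^\tau)_{\tau\in\R}$ in $\cF^r$ which are $C^r$ in $(\tau,\theta,x)$ and satisfy $F^{\tau+1}=F^\tau+1$ and the twist condition $\partial_\tau F^\tau>0$. With the $C^r$-topology this is a Baire space.

\begin{thm}\label{t.families}
Under the assumptions of Theorem \ref{t.main}, there is a residual set of families in $\cP^r$ for which $\tau\mapsto\rho(F^\tau)$ is a devil's staircase.
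\end{thm}

\section{Notation and preliminaries}

Fix $\omega$ as in Theorem \ref{t.main}. By the Diophantine condition and transference \cite[Chapter V]{Ca}, there is $\sigma\ge2$ such that for all small $b$
\begin{equation}\label{e.dio}
\text{the return times to a ball of radius $b$ in $\T^d$ lie between $b^{-1/\sigma}$ and $b^{-\sigma}$.}
\end{equation}

Fix a finite $r\ge1$ and put $J=r+1$. The symbol $\|\cdot\|$ denotes the $C^{J+2}$-norm, and `close' refers to this norm unless we say otherwise. Constants $c,C>0$ may change from line to line. They depend only on $\omega$, on $r$, on the integer $k$ below, and on bounds for $\|F-x\|$ and $1/\partial_xF$. Scales such as $N$ and $\ell$ are large compared to these constants, and times are rounded to integers. We write $D=\partial_x$, and $B(X,\eps)$ for the closed $\eps$-neighbourhood of $X$.

For $i\le j$ let $F^{i,j}_\theta=F_{\theta+(j-1)\omega}\circ\dots\circ F_{\theta+i\omega}$ and $F_\theta^{j,i}=(F^{i,j}_\theta)^{-1}$. We drop $\theta$ when the base orbit is fixed, and use the same symbols for the induced circle maps. Perturbations are written as
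\[
F[v]_\theta(x)=F_\theta(x+v(\theta,x)).
\]
The letter $t$ stands for functions of $\theta$ alone, so $F[t][t']=F[t+t']$. By monotonicity, $F$ is mode-locked if and only if $\rho(F[-\delta])=\rho(F[\delta])$ for some $\delta>0$. This can be checked along a single orbit.

\begin{lem}\label{l.trap}
Suppose that along some base orbit there are times $n_1<n_2<\dots$ with bounded gaps, non-empty intervals $I_j\subset\R$ of length at most $1$, and $\eps>0$ such that $B(F^{n_j,n_{j+1}}(I_j),\eps)\subset I_{j+1}$ for all $j$. Then $F$ is mode-locked.
\end{lem}

\begin{proof}
For all small constants $\tau$, an orbit of $F[\tau]$ which starts in $I_1$ passes through every $I_j$.
\end{proof}

We describe hyperbolicity over finite times as follows.

\begin{definition}
A \emph{gate} of order $k$ and radius $\eps<1/(10k)$ is a pair $(U,S)$ of non-empty subsets of $\T$, with at most $k$ points each, such that $\dist(U,S)\ge5\eps$. A circle diffeomorphism $g$ is a \emph{link} from $(U,S)$ to $(U',S')$, with factor $\kappa\le1/2$, if
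\[
g(\T\setminus B(S,\eps))\subset B(U',\eps),\qquad Dg\le\kappa\text{ on }B(U,2\eps),\qquad Dg^{-1}\le\kappa\text{ on }B(S',2\eps).
\]
A composition $F^{a,b}$ is a \emph{chain} with $p$ links and \emph{mesh} $A$ if there are times $a=n_0<\dots<n_p=b$ with gaps at most $A$, and gates $(U_i,S_i)$ of a common radius $\eps\ge e^{-A}$, such that each $F^{n_{i-1},n_i}$ is a link from $(U_{i-1},S_{i-1})$ to $(U_i,S_i)$.
\end{definition}

The inverse of a link is a link, with the roles of $U$ and $S$ exchanged. So every statement about chains has a counterpart in backward time. An orbit $(x_j)$ through a chain lies in $B(S_i,\eps)$ before some gate and in $B(U_i,\eps)$ after it. Therefore each $j\in[a,b]$ satisfies
\begin{equation}\label{e.dich}
DF^{a,j}(x_a)\ge e^{-CA}2^{(j-a)/A}\qquad\text{or}\qquad DF^{j,b}(x_j)\le e^{CA}2^{-(b-j)/A}.
\end{equation}
For a circle homeomorphism $g$, let $c_k(g)=c_k(g^{-1})$ be the infimum of $\max\{1-|I|,|g(I)|\}$ over all unions $I$ of at most $k$ arcs. For a chain, let $I$ be the preimage of $B(U_i,\eps)$ with $i=\lfloor p/2\rfloor$. This gives
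\begin{equation}\label{e.ck}
c_k(F^{a,b})\le\kappa^{p/2-2}.
\end{equation}

\begin{lem}\label{l.smooth}
Let $\nu\le J+1$. Suppose the fibre maps depend on a parameter $z$, and that they and their $x$-derivatives have bounded derivatives in $(z,x)$ up to order $\nu$. Consider a parameter for which $g=F^{a,b}$ is a chain of order one with $p$ links and mesh $A$. Then the following holds there for derivatives of order $1,\dots,\nu$.
\begin{itemize}
\item[(a)] On $\T\setminus B(S_0,\eps)$, the derivatives of $g$ are bounded by $e^{CA}$, those of $\log Dg$ are bounded by $pe^{CA}$, and $\log Dg$ varies by at most $CA^2$.
\item[(b)] If $x(z),x'(z)\notin B(S_0,\eps)$ have derivatives bounded by $Q\ge1$, then $g(x(z))-g(x'(z))$, taken modulo $1$, and its derivatives are bounded by $2^{-p}(pQe^A)^C$.
\end{itemize}
\end{lem}

\begin{proof}
Let $x_i$ be the position at the $i$th gate. A derivative of $x_{i+1}$ is the same derivative of $x_i$ times the $x$-derivative of the link, plus a polynomial in lower derivatives of $x_i$ with coefficients at most $e^{CA}$. The multiplier is at most $1/2$ for $i\ge1$. Induction on the order gives the bound for $g$, and summation over the links gives the one for $\log Dg$. The images of the arc have total length at most $\sum_iA\min\{1,e^{CA}2^{-i}\}\le CA^2$, which bounds the distortion. For (b), write the difference as an integral of $Dg\le2^{-p}e^{CA}$ and use (a).
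\end{proof}

\begin{lem}\label{l.junction}
Let $g,g'$ be chains of order one, mesh $A$ and the same radius, with at least $p$ links each. Let $u\in\R$ lift the image under $g$ of its first point $U$, and let $s\in\R$ lift the preimage under $g'$ of its last point $S$.
\begin{itemize}
\item[(a)] $g'$ maps $[s+2^{1-p},s+1-2^{1-p}]$ into a single lift of its last arc $B(U,\eps)$.
\item[(b)] Suppose the \emph{mismatch} $u+t-s$ has distance at least $e^{-K}$ from $\Z$, where $K\ge A$ and $p\ge CAK$. Then $x\mapsto g'(g(x)+t)$ is a link between the outer gates.
\end{itemize}
\end{lem}

\begin{proof}
A point whose orbit under $g'$ lies in $B(S_i,\eps)$ at the $i$th gate is within $2^{-i}$ of $s+\Z$. This proves (a). In (b), $g$ maps the complement of its first arc $B(S,\eps)$ to within $2^{1-p}$ of $u$. So these orbits enter the arcs $B(U_i,\eps)$ of $g'$ after at most $CK$ links. On the first arc $B(U,2\eps)$ the total derivative is at most $2^{-p}e^{CAK}\le1/2$. The inverse is symmetric.
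\end{proof}

By (a), when a small mismatch changes from negative to positive, the lift of $B(U,\eps)$ in which orbits end moves up by exactly one.

The last lemma is a sparsity argument of the kind used in \cite{Ga}.

\begin{lem}\label{l.islands}
Let $h$ be large and $h^+=h^{40^{m+1}}$. Suppose that the part of $T\subset\Z$ in any interval of length $2h^+$ is covered by $m$ intervals of length $h$. Then $T$ is partitioned into \emph{islands} $I$, each with a \emph{size} $\ell\in[h,(h^+)^{1/40}]$, such that $\operatorname{diam}I\le\ell$ and $\dist(I,T\setminus I)>\ell^{30}$. The island of $n\in T$ and its size are determined by $T\cap[n-h^+,n+h^+]$, by a translation invariant rule.
\end{lem}

\begin{proof}
Let $\ell_j=h^{40^j}$ for $0\le j\le m$. Call $I\subset T$ isolated if it satisfies the two inequalities with some $\ell_j$. Given $n\in T$, an interval of length $h$ meets at most one of the sets $\{n':\ell_j/2<|n'-n|\le2\ell_j^{30}\}$. So one of them misses $T$, and $n$ lies in an isolated set. Two isolated sets are nested or disjoint. Take the maximal ones, each with its least admissible $\ell_j$.
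\end{proof}

\section{Strategy of the proof}

Openness is clear. Smooth maps are dense in $\cF^r$, and the topology of $\cF^\infty$ is generated by the $C^r$-topologies. So Theorem \ref{t.main} follows if, for finite $r$, we refute the following assumption.
\begin{equation}\label{e.U}
\text{There is a non-empty $C^r$-open set $\cU\subset\cF^\infty$ without mode-locked maps.}
\end{equation}
We do this in six steps.
\begin{itemize}
\item[\bf Step 1] We find $F_0\in\cU$ whose fibre exponents are all non-zero. For this we define a forced version of Arnold's complex rotation number (see \cite{BG}) and apply Avila's analytic continuation argument \cite{Av} to it.
\item[\bf Step 2] We add a small random smooth function of $\theta$, in the spirit of Chulaevsky \cite{Ch}. Afterwards \emph{every} long orbit segment is hyperbolic apart from a few short defects.
\item[\bf Step 3] We reduce the number of attractors to one.
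\item[\bf Step 4] A point at which the attractor meets the repeller is called a \emph{neck}. Necks correspond to the critical points of \cite{Y,WX}. By a maximum principle on $\T^d$ we find necks at which the gradients of the mismatch have $0$ in their convex hull.
\item[\bf Step 5] Sending one orbit through two necks lets us change the Taylor series of the mismatch term by term. This yields a neck which is flat to order $J$. The idea of building tangencies of high order from simpler ones is due to Gonchenko, Turaev and Shilnikov \cite{GTS}. Only this step needs $d\ge2$.
\item[\bf Step 6] Near a flat neck, a $C^r$-small perturbation decides whether orbits make an extra turn, and the decision may vary with $\theta$ on extremely fine scales. We use the visits to this region as switches which undo the turns gained or lost at the defects. As in \cite{ABD2,Z}, the local constructions are patched together in $d+1$ rounds.
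\end{itemize}
The last two steps replace the pairwise cancellation used for one frequency. We do not look for a second hypersurface of crossings that matches a given one. We create it inside the flat region.

\section{Proof of Theorem \ref{t.main}}

We assume \eqref{e.U} throughout this section. The \emph{exponent} of an invariant measure $\mu$ of \eqref{e.skew} is $\int\log DF\,d\mu$. Step 1 is the following statement.

\begin{prop}\label{p.1}
Some $F_0\in\cU$ has no ergodic measure with exponent zero.
\end{prop}

Fix $F\in\cU$ and a small $c_0>0$. Call a smooth function $v=v^0+\eps v^1:\T^d\times\T\to\C$ \emph{admissible} if $v^0$ is real and
\[
|v^0|,|Dv^0|\le c_0,\qquad0<\eps\le c_0,\qquad|v^1|,|Dv^1|\le2,\qquad\im v^1\ge1/2 .
\]

\begin{lem}\label{l.w}
To each admissible $v$ one can assign $w(v)\in\C$ with $\im w(v)>0$, continuously in $v$ and holomorphically along holomorphic families, such that for $G=F[v^0]$:
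\begin{itemize}
\item[(a)] $|w(v)-\rho(G)|^2\le C\im w(v)$; in particular $w$ is bounded;
\item[(b)] if $G$ has an ergodic measure with exponent zero, then $w(v^0+\eps v^1)\to\rho(G)$ as $\eps\to0$, uniformly in $v^1$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $\theta$, and use a subscript $n$ for the fibre over $\theta+n\omega$. Let $\Sigma_n\subset\C$ be the strip between the curve $\{x+v_n(x)\}$ and $\R$. Denote its boundary point $x+v_n(x)$ by $P_n(x)$. Glue the point $x\in\R$ of $\Sigma_n$ to $P_{n+1}(F_n(x))$. We identify the resulting surface with $\C$ by
\[
\Sigma_n\ni x+(1-y)v_n(x)\ \longleftrightarrow\ (1-y)x+yF_n(x)-i(n+y),\qquad 0\le y\le1 .
\]
The conformal structures of the strips give a $1$-periodic Beltrami coefficient on $\C$. It has norm less than one and depends holomorphically on $v$. Let $\phi_\theta$ be the quasiconformal solution which fixes $0$ and commutes with the unit translation. It is continuous in $(\theta,v)$ and holomorphic in $v$ \cite{Ah}. Put
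\[
w(v)=\int_{\T^d}\big(\phi_\theta(P_0(0))-\phi_\theta(P_1(0))\big)\,d\theta .
\]
Replacing $\theta$ by $\theta+\omega$ shifts the strips and changes $\phi_\theta$ by a constant. The area of $\phi_\theta(\Sigma_0\cup\dots\cup\Sigma_{n-1})/\Z$ is $\im(\phi_\theta(P_0(0))-\phi_\theta(P_n(0)))$ up to an error bounded in $n$. Hence $\im w$ is the mean area of $\phi_\theta(\Sigma_0)/\Z$, and it is positive. The function $\phi_\theta(P_0(x))-\phi_\theta(P_0(0))-x$ is continuous on $\T^d\times\T$. So for every $G$-invariant measure $\mu$,
\begin{equation}\label{e.w}
n\,(w-\rho(G))=\int\big(\phi_\theta(P_0(x))-\phi_\theta(P_n(G_\theta^{0,n}(x)))\big)\,d\mu(\theta,x).
\end{equation}

To estimate the integrand, let $h_j=\eps/DG^{0,j}(x)$ for $-1\le j\le n$, and $H=\sum h_j$. Cut the rectangle $R=(-H,H)\times(0,H)$, from top to bottom, into layers of heights $h_{-1},\dots,h_n$. Send the point with abscissa $\xi$ and relative depth $y\in[0,1]$ in the $j$th layer to
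\[
x'+v_j^0(x')+(1-y)\eps v^1_j(x')\in\Sigma_j,\qquad\text{where } x'=G^{0,j}(x+\xi).
\]
Assume that $n=1$, or that $\eps$ is small in terms of $n$. Then $H<1/2$, and $DG^{0,j}(x+\xi)/DG^{0,j}(x)$ lies in $[1/2,2]$. So this map, followed by $\phi_\theta$, is a $C$-quasiconformal map of $R$ onto a simply connected domain $\Omega$ that is disjoint from its integer translates. The inradius of $\Omega$ is at most $\min\{1,\operatorname{area}(\Omega)^{1/2}\}$.

The two points in \eqref{e.w} come from points of $R$ at hyperbolic distance at most $C+C\log(H^2/h_{-1}h_n)$. Quasiconformal maps between simply connected domains are hyperbolic quasi-isometries. By Koebe's theorem, the integrand is therefore bounded by
\[
C\Big(1+\log n+\max_{-1\le j\le n}|\log DG^{0,j}(x)|\Big)\min\{1,\operatorname{area}(\Omega)^{1/2}\}.
\]
For $n=1$ the mean area of $\Omega$ is at most $3\im w$, and (a) follows. If $\mu$ is ergodic with exponent zero, the mean of the bracket is $o(n)$. Letting $\eps\to0$ and then $n\to\infty$ gives (b).
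\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p.1}]
Suppose not. Take $0<\delta\ll c_0$ with $F[\tau]\in\cU$ for $|\tau|\le\delta$. By Theorem \ref{t.WZ} and smoothing, there is a smooth real $v_*$ with $|v_*|,|Dv_*|\le\delta/10$ such that $F[v_*]$ is mode-locked. Following \cite{Av}, set
\[
v_{z,\zeta}=z+\zeta(1-z^2/\delta^2)v_*,\qquad|\zeta|<2,
\]
for $z$ in the half-disc $\{|z|\le\delta,\ \im z>0\}$. Let $z_0=i\delta/2$. On the semicircle we have $|1-z^2/\delta^2|=2\im z/\delta$. So $v_{z,\zeta}$ is admissible there and at $z_0$ for all $\zeta$, with $v^0=\operatorname{Re}z$ and $\eps=\im z$. For real $\zeta$ it is admissible at all $z=\tau+i\eps$ in the half-disc, with $v^0=v_{\tau,\zeta}$. If $\varpi$ is harmonic measure seen from $z_0$, then
\[
\Phi(\zeta)=\im w(v_{z_0,\zeta})-\int_{\text{semicircle}}\im w(v_{z,\zeta})\,d\varpi(z)
\]
is harmonic in $|\zeta|<2$. For real $\zeta$, it equals the $\varpi$-integral over $(-\delta,\delta)$ of the boundary values of the bounded positive harmonic function $\im w(v_{z,\zeta})$.

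For small real $\zeta$, all $F[v_{\tau,\zeta}]$ lie in $\cU$, so $\Phi(\zeta)=0$ by Lemma \ref{l.w}(b). By analyticity $\Phi(1)=0$. Thus $w(v_{z,1})$ has real boundary values almost everywhere on $(-\delta,\delta)$. By Lemma \ref{l.w}(a) they equal $\rho(F[v_{\tau,1}])$, which is constant for $\tau$ near $0$. Hence $w(v_{z,1})$ is a real constant. This contradicts $\im w>0$.
\end{proof}

From now on we work near $F_0$. We say that $F_0$ has \emph{type $k$} if for every $K$ there are maps $F$ arbitrarily close to $F_0$, with arbitrarily small $b>0$, a point $\theta$ and $n\le1/b$, such that
\begin{equation}\label{e.type}
c_k(F_\theta^{0,n})\le b^K,\quad\text{even after changing each fibre map by at most $b$ in $C^1$.}
\end{equation}

\begin{lem}\label{l.type}
$F_0$ has type $k$ for some $k\ge1$.
\end{lem}

\begin{proof}
The conditional measures of an ergodic measure $\mu$ with negative exponent have finite support \cite{RW}. By bounded distortion, almost every atom lies in a maximal open \emph{stable interval}, on whose compact subsets $DF_0^{0,n}$ decays at the rate given by the exponent. This interval is not the whole circle, and its points are forward generic for $\mu$. For positive exponents the same holds in backward time.

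There are only finitely many ergodic measures. Otherwise take a sequence of distinct ones. In each fibre, form the set of accumulation points of all their atoms. This is a non-empty invariant random compact set, so it carries an ergodic measure $\mu$ \cite[Section 1.6]{Ar}. The stable or unstable interval of a typical atom of $\mu$ then contains typical atoms of other ergodic measures, which is impossible.

Let $U(\theta)$ and $S(\theta)$ be the finite sets of all atoms with negative and positive exponent. By Poincar\'e recurrence, distinct atoms are not asymptotic. So stable intervals are disjoint and contain one atom each. Their endpoints form a finite invariant set, hence are atoms, and therefore belong to $S(\theta)$. The symmetric statement holds for unstable intervals. It follows that $U(\theta)$ and $S(\theta)$ alternate and have a common cardinality $k$, and that the stable intervals are the components of $\T\setminus S(\theta)$.

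Let $2\lambda$ be the least modulus of an exponent, and let $p$ be given. Choose $\eps$ small and then $A$ large. Outside a set of $\theta$ of measure $1/(2p)$, the map $(F_0)_\theta^{0,A}$ is a link between these gates with factor $e^{-\lambda A}/2$, and it sends the complement of $B(S(\theta),\eps)$ into $B(U(\theta+A\omega),\eps/2)$. So some $\theta$ starts a chain of $p$ such links. The chain survives, with factor $e^{-\lambda A}$, all changes of size $b=e^{-CA}$. For $p$ large, \eqref{e.ck} gives \eqref{e.type}.
\end{proof}

Step 2 spreads this property from one orbit segment to all of them. Put $W(N)=\exp(N^{1/3})$.

\begin{definition}
Let $m\le N^{1/2}$. A map $F$ is \emph{$(N,m,W)$-regular of order $k$} if the following holds. For some integer $q\in[e^N,e^{N^2}]$, certain cubes of the grid of mesh $1/q$ in $\T^d$ are declared \emph{good}. Each good cube carries a gate of order $k$, the gates have a common radius $\eps\ge e^{-N}$, and:
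\begin{itemize}
\item[(R1)] for every $\theta$, the times $n\in[0,W]$ at which $\theta+n\omega$ is not in a good cube are covered by $m$ intervals of length $10N$;
\item[(R2)] if $\theta,\dots,\theta+n\omega$ are in good cubes and $N\le n\le2N$, then $F_\theta^{0,n}$ is a link with factor $e^{-N/m}$, and it remains one if each fibre map is changed by at most $e^{-N^2}$ in $C^1$.
\end{itemize}
We omit $W$ if $W=W(N)$. We say \emph{safely regular} if (R2) holds with $e^{-N^2/2}$ in place of $e^{-N^2}$.
\end{definition}

We also speak of good and bad points and times. An interval of good times of length at least $N$ is a chain of mesh $2N$. Maps within $Ce^{-N^2}$ of a safely regular map are regular. The number $m$ may always be increased.

For $\mathbf x\in\T^{k+1}$, let $\gap(\mathbf x)$ be the least distance between two entries. The next estimate is a variant of the contraction on average used by Le Page \cite{LP}.

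\begin{lem}\label{l.moment}
For every circle diffeomorphism $g$ and every $\mathbf x$ with $\gap(\mathbf x)>0$,
\[
\int_\T\Big(\frac{\gap(g(\mathbf x+t))}{\gap(\mathbf x)}\Big)^{1/2}dt\le Cc_k(g)^{1/2}\qquad\text{and}\qquad\int_\T(Dg)^{1/2}\le2c_k(g)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $I$ be a union of at most $k$ arcs with $1-|I|\le\delta$ and $|g(I)|\le\delta$. The second bound is the Cauchy--Schwarz inequality on $I$ and on its complement.

For the first, let $Y$ be an arc of length $\gamma=\gap(\mathbf x)$ between two entries. The ratio is at most $\psi(t)=|g(Y+t)|/\gamma$, and $\int\psi=1$. The integral of $\psi$ over $\{t:Y+t\subset I\}$ is at most $\delta$. The set of $t$ for which some entry falls outside $I$ has measure at most $(k+1)\delta$. By Cauchy--Schwarz, both sets contribute at most $C\delta^{1/2}$. For the remaining $t$, the arc $Y+t$ meets $\partial I$, and two entries lie in the same arc of $I$. They contribute at most $2k\gamma(\delta/\gamma)^{1/2}$.
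\end{proof}

\begin{lem}\label{l.noise}
There is $C_*=C_*(\omega,r)$ with the following property. Let $m\le N^{1/10}$, $N^2\le W\le W(N)$, $e^{-\sqrt N}\le a\le W^{-C_*}$ and $0\le\delta\le1$. Suppose that for all $\theta$, $|\tau|\le\delta$ and $n\in[N,2N]$ there are times $0=n_0<\dots<n_p=n$ such that
\begin{equation}\label{e.hyp}
\prod_{i=1}^pa^{-3}c_k\big(F[\tau+t]_\theta^{n_{i-1},n_i}\big)\le e^{-2N/m}\qquad\text{whenever }|t|\le\sqrt a .
\end{equation}
Then there is a smooth $t$ with $\|t\|\le\sqrt a$ such that $F[\tau+t]$ is safely $(N,Cm,W)$-regular of order $k$ for all $|\tau|\le\delta$. Given up to $m$ points $\theta_i$, we may also require that for $\tau=0$ all points within $e^{-N^2}$ of $\theta_i+n\omega$, $|n|\le W$, are good.
\end{lem}

\begin{proof}
Cut $\T^d$ into cubes $Q$ of side about $W^{-2\sigma}$. Let $\chi_Q$ be a bump function equal to $1$ on $Q$ and supported in $2Q$. Let $t=\sum t_Q\chi_Q$, where the $t_Q$ are independent and uniform on $[0,a]$. Then $\|t\|\le\sqrt a$. By \eqref{e.dio}, the values of $t$ at $10W$ consecutive points of an orbit are independent, with densities at most $1/a$.

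Fix $(\theta,\tau)$ and let $G=F[\tau+t]$. Condition on the values at all times other than the $n_i$, and apply Lemma \ref{l.moment} to each factor in \eqref{e.hyp}. For $N\le n\le2N$ and fixed $\mathbf x$ and $x$, this gives
\begin{equation}\label{e.moments}
\mathbb E\,\gap(G^{0,n}(\mathbf x))^{1/2}\le e^{-N/m},\qquad\mathbb E\,DG^{0,n}(x)^{1/2}\le e^{-N/m}.
\end{equation}
The same holds for $G^{n,0}$. Here one uses the times $n_i-1$, which changes each $c_k$ by a bounded factor. Moreover $\mathbb E\,DG^{0,n}(x)\le C/a$ for all $|n|\le2N$, by integrating over the first random translation.

Put $K=N/((4k+10)m)$ and $\eps=e^{-2K}$. Let $\Lambda\subset\T$ have at most $5/\eps$ points and gaps at most $\eps/4$. Define
\[
\tilde U=\bigcup_{N\le n\le2N}G^{-n,0}(\Lambda),\qquad\tilde S=\bigcup_{N\le n\le2N}G^{n,0}(\Lambda).
\]
Let $U\subset\tilde U$ and $S\subset\tilde S$ be maximal $\eps/4$-separated subsets, chosen greedily in a fixed order. Call $(\theta,\tau)$ \emph{typical} if
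\begin{itemize}
\item[(i)] $U$ and $S$ have at most $k$ points, and $\dist(U,S)\ge5\eps$;
\item[(ii)] on $U$ we have $DG^{0,n}\le e^K$ for $0\le n\le2N$ and $DG^{0,n}\le e^{-N/m}$ for $N\le n\le2N$, and the same holds for $DG^{0,-n}$ on $S$.
\end{itemize}
Apply \eqref{e.moments} to all $(k+1)$-tuples, conditioning on the noise outside $[-N,N)$. It shows that $U$ or $S$ has more than $k$ points with probability at most $C(10N/\eps)^{k+1}\eps^{-1/2}e^{-N/m}\le e^{-K}$. The set $U$ depends only on negative times. The set $S$ is the translate by $-t(\theta)$ of a set that depends only on positive times. So the rest of (i) fails with probability at most $C\eps/a$. By the same independence and Markov's inequality, (ii) fails with probability at most $CNe^{-K}/a$. As $K\ge cN^{9/10}$, a pair is typical with probability at least $1-e^{-K/2}$. This event involves only the times $|n|\le2N$.

Let $q=\lceil e^{C_1N}\rceil$ with $C_1$ large. For given $\tau$, declare a cube good if it contains some $\theta$ such that $(\theta,\tau)$ is within $(d+1)/q$ of a typical pair. Give it the gate of such a pair.

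To check (R2), let $g$ be one of the perturbed compositions, from $(U,S)$ to $(U',S')$. By (ii) and bounded distortion, $Dg\le3e^{-N/m}$ on $B(U,2\eps)$, and likewise for $g^{-1}$ on $B(S',2\eps)$. Also $g(\Lambda)\subset B(U',\eps/2)$ and $g^{-1}(\Lambda)\subset B(S,\eps/2)$. A point $x\notin B(S,\eps)$ is joined to a point of $\Lambda$ by an arc that misses $g^{-1}(\Lambda)$. The image of this arc has length at most $\eps/4$, so $g(x)\in B(U',\eps)$.

Suppose (R1) fails with $m'$ intervals. Then for some point $(\theta,\tau)$ of the $1/q$-lattice there are $m'$ times $n\le W$, pairwise $10N$ apart, at which $(\theta+n\omega,\tau)$ is not typical. This has probability at most $(3q)^{d+1}(2We^{-K/2})^{m'}$, which is less than $1/2$ for $m'=Cm$. The last requirement fails with probability at most $3mWe^{-K/2}<1/2$.
\end{proof}

\begin{lem}\label{l.next}
Let $F[\tau]$ be $(N,m,W)$-regular of order $k$ for $|\tau|\le\delta$. Let $|t_0|\le e^{-2N^2}$ and $N^{15}\le N'\le W/2$. Then Lemma \ref{l.noise} applies to $F[t_0]$ with parameters $N'$, $10m$, $W(N')$ and $a=e^{-\sqrt{N'}}$.
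\end{lem}

\begin{proof}
By (R1), $[0,n]$ splits into at most $2m+1$ intervals, and the bad ones have total length at most $CmN$. By (R2) and \eqref{e.ck}, the product in \eqref{e.hyp} is at most $a^{-6m-3}\exp(CN-N'/4m)\le\exp(-N'/5m)$.
\end{proof}

\begin{prop}\label{p.2}
Let $F_0$ have type $k$. Then there are $F_1$ arbitrarily close to $F_0$, an arbitrarily small $\delta>0$, scales $N_{j+1}=\lceil\exp(N_j^{1/4})\rceil$, numbers $m_j\le C^jm_1$, and functions $t_j$ with $\|t_j\|\le\delta/2$, such that $F_1[t_j+\tau]$ is $(N_i,m_i)$-regular of order $k$ for all $i\le j$ and $|\tau|\le\delta$.
\end{prop}

\begin{proof}
Take $F,b,\theta$ as in \eqref{e.type}, with $K$ large. Let $m=b^{-2\sigma}$, $N=m^{10}$, $W=N^{20}$ and $a=b^{K/10}$. By \eqref{e.dio}, an orbit segment of length at least $N$ contains $p\ge N/m$ disjoint blocks which start within $cb$ of $\theta$ and to which \eqref{e.type} applies. Using $c_k\le1$ between the blocks, the product in \eqref{e.hyp} is at most $b^{Kp}a^{-9p}\le e^{-2p}$. So Lemma \ref{l.noise} gives a safely $(N,Cm,W)$-regular map $F_1$.

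Let $\delta=e^{-N^2}$ and $N_1=N^{15}$, and apply Lemmas \ref{l.next} and \ref{l.noise} repeatedly. The perturbations made after scale $N_i$ add up to less than $e^{-N_i^2}$. So regularity at that scale persists.
\end{proof}

Note that $m_j\le\log\log N_{j-1}$ for large $j$. The next proposition is Step 3.

\begin{prop}\label{p.3}
$F_0$ has type one.
\end{prop}

\begin{proof}
Suppose $F_0$ has type $k\ge2$. We show that it has type $k-1$. Take an $(N,m)$-regular $F\in\cU$ of order $k$ close to $F_0$, with $N$ large and $m\le\log\log N$. Apply Lemma \ref{l.islands} with $h=N^2$ to the bad times of some orbit. This is possible since $2h^+\le W(N)$.

Consider an island of size $\ell$. Call the first time after it $0$, and let $L=\ell^{10}$. Let $u_i$ be the images at time $0$ of the points $U$ of the gate at time $-L$. Let $s_j$ be the preimages at time $0$ of the points $S$ of the gate at time $L$. The image of $B(U,2\eps)$ lies within $e^{-\ell^8}$ of $\{u_i\}$, and the preimage of $B(S,2\eps)$ lies within $e^{-\ell^8}$ of $\{s_j\}$.

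If $\dist(\{u_i\},\{s_j\})\ge e^{-\ell^4}$, then $F^{-L,L+N}$ maps $B(U,2\eps)$ into the set $B(U,\eps)$ of the final gate. If this held for every island, $F$ would be mode-locked by Lemma \ref{l.trap}. So we may assume $\dist(u_1,s_1)<e^{-\ell^4}$.

We claim that there is $v(x)$ with $\|v\|\le e^{-\ell}$ such that the points $u_i+v(u_i)$ have distance at least $e^{-2\ell^3}$ from $\{s_j\}$ and lie in at most $k-1$ components of $\T\setminus\{s_j\}$. Suppose first that one of the two sets has fewer than $k$ points, or has two points within $e^{-\ell^2}$. Then take a constant $v$ which makes the distance between the sets at least $e^{-2\ell}$. Otherwise we can move the $u_i$ independently by up to $e^{-\ell^3}$. Move all of them away from $\{s_j\}$, and consider the two choices which put $u_1$ on either side of $s_1$. They cannot both occupy all $k$ components. This proves the claim.

Multiply $v$ by a bump function in $\theta$ of radius $L^{-2\sigma}$, so that between the times $\pm2L$ it acts only at time $0$. Let $Y$ be the union of the occupied components of $\T\setminus B(\{s_j\},e^{-\ell^8})$. The image of $Y$ at time $2L$ has measure at most $e^{-\ell^8}$. So does the complement of its preimage at time $-2L$. Hence $c_{k-1}\le e^{-\ell^8}$ for this block. Changing the fibre maps by $b=e^{-\ell^5}$ preserves the links and moves the $u_i$ and $s_j$ by at most $be^{C\ell}$, so the argument is unaffected. This is \eqref{e.type} for $k-1$.
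\end{proof}

From now on all gates have order one. Let $F$ be $(N,m)$-regular, $\ell\ge N^2$ and $L=\ell^{100}\le W(N)$. Suppose that $\theta_*+n\omega$ is good for $\ell\le|n|\le L$. We call these two time intervals the \emph{legs}. Choose $x\notin B(S,\eps)$ at time $-L$ and $y\notin B(U,\eps)$ at time $L$. For $\theta$ near $\theta_*$ define the \emph{mismatch function}
\[
\Delta(\theta)=F_\theta^{-L,0}(x)-F_\theta^{L,0}(y)\mod1 .
\]
By Lemma \ref{l.smooth}, on the ball of radius $ce^{-N^2}$ around $\theta_*$:
\begin{itemize}
\item[(M1)] the derivatives of $\Delta$ up to order $J+1$ are bounded by $e^{C\ell}$;
\item[(M2)] other choices of $x,y$, or longer good legs, change $\Delta$ by at most $e^{-\ell^{90}}$ in $C^{J+1}$;
\item[(M3)] passing to $F[t]$ with $\|t\|\le ce^{-N^2}$ changes $\Delta$ by at most $e^{C\ell}\|t\|$ in $C^J$.
\end{itemize}
For (M3), treat the coefficient of $t/\|t\|$ as one more parameter.

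\begin{definition}
Let $P_1,\dots,P_M$, $M\le m$, be polynomials on $\R^d$ of degree at most $J$ with $P_i(0)=0$. Points $\theta_1,\dots,\theta_M$ form a \emph{system of necks} of size $\ell$ with \emph{jets} $P_i$ if
\begin{itemize}
\item[(N1)] $\theta_i+n\omega$ is good for $\ell\le|n|\le L$;
\item[(N2)] $\dist(\theta_i+n\omega,\theta_j)\ge e^{-\ell}$ for $|n|\le L$, unless $i=j$ and $n=0$;
\item[(N3)] the $J$-jet at $\theta_i$ of the mismatch function $\Delta_i$ is within $e^{-\ell^2}$ of $P_i$.
\end{itemize}
The system is \emph{exact} if equality holds in (N3) for some choice of the points $x,y$.
\end{definition}

We can now state Step 4.

\begin{prop}\label{p.4}
Arbitrarily close to $F_0$ there is a map with a system of necks, of arbitrarily large size, whose jets satisfy $\sum_ic_i\nabla P_i(0)=0$ for some $c_i>0$.
\end{prop}

\begin{proof}
We use Proposition \ref{p.2} with $k=1$ and $j$ large. Let $F=F_1[t_j]$, $N=N_{j-1}$, $\bar N=N_j$, $m=m_j\le\log\log N$ and $n=\lfloor W(\bar N)\rfloor$.

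Since $F_1\in\cU$, we have $\rho(F_1[-\delta/2])<\rho(F_1[\delta/2])$. Let $y_0/n$ be the mean of these two numbers. For all $\theta$ and $|x|,|y-y_0|\le\sqrt n$ there is a unique $\tau=\tau(\theta,x,y)\in(-\delta,\delta)$ with $F[\tau]_\theta^{0,n}(x)=y$, and it depends smoothly on $(\theta,x,y)$. Choose a point at which
\[
\tau(\theta,x,y)-\big(x^2+(y-y_0)^2\big)/n
\]
is maximal. It is an interior point. So $\nabla_\theta\tau=0$ and $|\partial_x\tau|,|\partial_y\tau|\le2/\sqrt n$ there. Let $G=F[\tau]$, let $(\theta_l,x_l)$ be the corresponding orbit, and put
\[
\beta_l=\nabla_\theta G(\theta_l,x_l),\qquad w_l=DG^{l,n}(x_l)\Big/\sum_{i=0}^{n-1}DG^{i,n}(x_i).
\]
Implicit differentiation gives
\begin{equation}\label{e.balance}
\sum_{l=0}^{n-1}w_{l+1}\beta_l=0,\qquad\sum_{l=0}^{n-1}w_l=1,\qquad w_0,w_n\le2/\sqrt n .
\end{equation}
We show that the weights $w_l$ concentrate near a few necks.

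Let $Y\subset[0,n]$ be the $\bar N^3$-neighbourhood of $\{0,n\}$ and of the times that are bad at scale $\bar N$. It has at most $m+2$ components, each of length at most $\bar N^4\le W(N)$. By \eqref{e.dich}, $w_l\le e^{-\bar N}$ outside $Y$, and at all endpoints of components other than $0$ and $n$. In each component, the times that are bad at scale $N$ are covered by $m$ intervals of length $10N$. Let $E$ consist of one point from each of these intervals and of the endpoints of the components. Then $\#E\le(m+2)^2$, and \eqref{e.dich} at scale $N$ gives
\begin{equation}\label{e.weights}
w_l\le e^{CN}\sum_{i\in E}2^{-|l-i|/2N}w_i\qquad\text{for }l\in Y .
\end{equation}

List the numbers $|i-i'|$ and $-\log w_i$ for $i,i'\in E$. By \eqref{e.dio}, for each pair $i\ne i'$ there is at most one $l$ with $|l|\le W(N)$ and $\dist(\theta_i+l\omega,\theta_{i'})\le e^{-N}$. If it exists, add $|l|$ and $-\log\dist(\theta_i+l\omega,\theta_{i'})$ to the list. The list has at most $Cm^4$ entries. So there is $\ell$ of the form $N^{2\cdot1000^\nu}$, with $\ell^{999}\le\exp(N^{1/10})$, such that no entry lies in $(\ell/2,\ell^{999})$. Put $L=\ell^{100}$.

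Call $i\in E$ \emph{heavy} if $w_i\ge e^{-\ell/2}$. Otherwise $w_i\le\exp(-\ell^{999})$. The endpoints of the components of $Y$ are not heavy, and heavy times exist by \eqref{e.balance} and \eqref{e.weights}. The set $E$ falls into clusters of diameter at most $\ell/2$ which are $\ell^{999}$ apart. Consecutive weights are comparable, so a cluster with one heavy time consists of heavy times. Let $E'$ contain one time from each such cluster. For $i\in E'$, the times $i+l$ with $\ell\le|l|\le L^2$ lie in $Y$ and are good at scale $N$.

For $i\in E'$ we have $x_{i-L}\notin B(S,\eps)$. Otherwise backward contraction would give
\[
w_{i-L^2}\ge2^{L^2/3N}w_{i-L}\ge2^{L^2/3N}e^{-CL}>1 .
\]
Likewise $x_{i+L}\notin B(U,\eps)$. So these two points define a mismatch function $\Delta_i$ for $G$, and
\[
\Delta_i(\theta_i)=0,\qquad w_i\nabla\Delta_i(\theta_i)=\sum_{l=i-L}^{i+L-1}w_{l+1}\beta_l .
\]
By \eqref{e.balance} and \eqref{e.weights}, $\sum_{i\in E'}w_i\nabla\Delta_i(\theta_i)=O(e^{-\ell^{90}})$.

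Suppose that $i\ne i'$ in $E'$ violate (N2). By the choice of $\ell$, $\dist(\theta_i+l\omega,\theta_{i'})\le\exp(-\ell^{999})$ for some $|l|\le\ell/2$. By Lemma \ref{l.smooth}(b), the two terms of $\Delta_{i'}(\theta+l\omega)$ are then the images under $G_\theta^{0,l}$ of the two terms of $\Delta_i(\theta)$, up to $O(e^{-\ell^{80}})$ in $C^1$. Hence
\[
\nabla\Delta_{i'}(\theta_{i'})=DG_{\theta_i}^{0,l}(x_i)\,\nabla\Delta_i(\theta_i)+O(e^{-\ell^{70}}).
\]
So we can pass to a maximal subset of $E'$ satisfying (N2), and obtain $\sum c_i\nabla\Delta_i(\theta_i)=O(e^{-\ell^{60}})$ with $c_i\ge e^{-\ell}$. Let the $P_i$ be the jets of the $\Delta_i$, with one gradient corrected so that the sum vanishes. Finally, replace $m$ by $(m+2)^2$.
\end{proof}

For Step 5 we need to carry a system of necks to larger scales without changing its jets.

\begin{lem}\label{l.promote}
Let $F$ have a system of necks $\theta_i$ of size $\ell$ with jets $P_i$. Put $N'=\ell^{20}$, $W'=W(N')$ and $\varrho=W'^{-3\sigma}$, and let $N'^2\le\ell'\le W'^{1/100}$. Let $\theta_i'$ be within $e^{-\ell^2}$ of $\theta_i$. Assume that for $|n|\le W'$ any two points $\theta_i'+n\omega$ and $\theta_j'$ are equal or $4\varrho$ apart, and that they are not equal for $0<|n|\le\ell'^{100}$. Then there is $t$ with $\|t\|\le e^{-\ell}$ such that:
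\begin{itemize}
\item[(a)] $F[t]$ is safely $(N',Cm)$-regular, and the balls $B(\theta_j',2\varrho)$ contain no good point;
\item[(b)] if $|n|\le W'$ and $\theta_i'+n\omega$ is none of the $\theta_j'$, then all points within $e^{-N'^2}$ of it are good;
\item[(c)] the $\theta_i'$ form an exact system of necks of size $\ell'$ with jets $P_i$.
\end{itemize}
\end{lem}

\begin{proof}
A perturbation supported near $\theta_i$ and away from the rest of its orbit segment is simply added to $\Delta_i$. By (M1) and (N3), the jet of $\Delta_i$ at $\theta_i'$ is within $e^{C\ell-\ell^2}$ of $P_i$. Correct it to $P_i$ by a polynomial times a bump function of radius $e^{-\ell}/3$. By (N2) these corrections do not interfere. Their norm is less than $e^{-2\ell}$.

Now apply Lemmas \ref{l.next} and \ref{l.noise} with the points $\theta_i'$. The noise has norm at most $e^{-\ell^{10}/2}$. By (M3) it changes the jets by less than $e^{-\ell^9}$.

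Next compare $\Delta_i$ with the mismatch function whose legs have length $\ell'^{100}$ and use the new gates. By (M2) we may take the old points $x,y$ outside the respective arcs of both the old and the new gates at the times $\mp L$. The times from $-L$ to $0$ and from $0$ to $L$ form chains of mesh $2N'$. By Lemma \ref{l.smooth}, the two jets differ by less than $e^{-\ell^{70}}$.

Correct the jets once more, with bump functions supported in $B(\theta_i',2\varrho)$. Since $\log(1/\varrho)\le\ell^7$, this costs at most $e^{-\ell^8}$. Declare the cubes which meet these balls bad. By \eqref{e.dio}, this adds at most $M$ bad times in (R1).
\end{proof}

Points $\theta_i'$ without any coincidences always exist. They can be chosen one after another, since $CMW'\varrho^d\ll e^{-d\ell^2}$. So the lemma can be iterated, which makes $N$ arbitrarily large while the jets stay fixed. Taking $\ell'$ maximal each time, we also reach $m\le\log\log N$. By (a), further changes inside the balls $B(\theta_j',2\varrho)$ do not affect regularity.

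In Step 5, each operation on a system of size $\ell$ adds a function of $\theta$ of norm at most $Ce^{-\ell}$ and increases the size. Since we start from an arbitrarily large size, all maps stay close to $F_0$.

\begin{lem}\label{l.term}
Consider a system of necks with jets $P_1,\dots,P_M$, $M\ge2$, and let $\xi=\nabla P_1(0)$. Let $1\le\nu\le J$ and $a\in\R$, with $a\ge0$ if $\nu$ is odd. Then a further perturbation has an exact system of necks with jets $P_2',P_3,\dots,P_M$, where
\[
P_2'(z)=P_2(z)+a(\xi\cdot z)^\nu+O(|z|^{\nu+1}).
\]
\end{lem}

\begin{proof}
We may assume $a\neq0$, and that $\ell$ is large compared to $a$ and $\xi$. By \eqref{e.dio} there is $n\in[e^{\ell^3},2e^{\ell^3}]$ such that $\theta_1'=\theta_2-n\omega$ is within $e^{-\ell^2}$ of $\theta_1$. Apply Lemma \ref{l.promote} with $\theta_2'=\theta_2$, $\ell'=N'^2$ and no other coincidences, and drop the primes. Now $\theta_1+n\omega=\theta_2$, and $\log n$ is about $N^{3/20}$.

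The times $1,\dots,n-1$ after $\theta_1$ form a chain of mesh $2N$, with gates at $n_0<\dots<n_p$ and $p\ge n/3N$. Over $\theta_1+z$, let $s(z)$ be the preimage of $S_p$ at time $0$, and let $u(z)$ be the image of $U_0$ at time $n$. Put
\[
\Gamma(z,x)=F^{0,n}_{\theta_1+z}(s(z)+x)-u(z)\mod1 .
\]
Use $s$ as the second term of $\Delta_1$ and $u$ as the first term of $\Delta_2$. Extend the two outer legs to distance $(2n)^{100}$ from $\theta_2$. By (M2), the jets of $\Delta_1$ and $\Delta_2$, as functions of $z$, are $P_1$ and $P_2$ up to $e^{-N^{100}}$. If we add the constant $x_*-\Delta_1(0)$ near $\theta_1$, the mismatch function at $\theta_2$ of size $2n$ becomes
\begin{equation}\label{e.comp}
\Delta_2(z)+\Gamma\big(z,\,x_*+\Delta_1(z)-\Delta_1(0)\big).
\end{equation}

To choose $x_*$ we estimate $\Gamma$ at $z=0$. Write $Q$ for any quantity of the form $(ne^{N^2})^C$, and note that $N\log Q\ll p/N$. Let $s_i$ and $u_i$ be the positions at the $i$th gate of the orbits of $s(0)$ and $u(0)$, lifted so that $s_i<u_i<s_i+1$. Put
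\[
X_i=1/DF^{0,n_i}(s(0)),\qquad Y_i=DF^{n_i,n}(u_i).
\]
Then $X_0$ and $Y_p$ are of order one, and $X_i/X_{i+1}$ and $Y_{i+1}/Y_i$ lie in $[2,e^{CN}]$. In particular $X_iY_i\le C2^{-p}$.

For $QX_p\le x\le1/Q$, the orbit of $s(0)+x$ has positions $y_i\in(s_i,u_i)$. There is a first index $i=i(x)\ge1$ with $y_i\notin B(S_i,2\eps)$. Both $[s_i,y_i]$ and $[y_i,u_i]$ have length at least $e^{-CN}$. One inverse link takes the first arc into $B(S_{i-1},2\eps)$, and the second arc misses $B(S_i,\eps)$. Now $x$ is the integral of $DF^{n_i,0}$ over the first arc, and $-\Gamma$ is the integral of $DF^{n_i,n}$ over the second. By Lemma \ref{l.smooth}(a), $x/X_i$ and $-\Gamma/Y_i$ are functions of $(z,y_i)$ whose derivatives are bounded by $Q$, and whose values and $y_i$-derivatives have modulus at least $1/Q$. Eliminating $y_i$, we get
\begin{equation}\label{e.Gamma}
\frac1Q\le\frac x{X_i},\ \frac{-\Gamma(0,x)}{Y_i}\le Q,\qquad|\partial_z^\alpha\partial_x^j\Gamma(0,x)|\le Q\,|\Gamma(0,x)|\,x^{-j}\quad(|\alpha|+j\le J).
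\end{equation}

The function $|\Gamma(0,x)|$ is decreasing. It exceeds $x^{1/2}$ at the lower end of the range and is below $x^\nu$ at the upper end. So there is $x_1$ with $|\Gamma(0,x_1)|=x_1^{\nu-1/2}$. From $X_iY_i\le C2^{-p}$ we get $x_1\le e^{-cp}$.

Let $h=x_1^{1-1/4\nu}$. For $x\ge h$, \eqref{e.Gamma} gives $i(x_1)-i(x)\ge cp/N$, and hence $|\Gamma(0,x)|\ll|\Gamma(0,x_1)|$. So the $\nu$th finite difference of $\Gamma(0,\cdot)$ at $x_1$ with step $h$ is dominated by the term $(-1)^\nu\Gamma(0,x_1)$. Consequently
\[
(-1)^{\nu+1}\partial_x^\nu\Gamma(0,x)\ge x_1^{\nu-1/2}/2h^\nu=x_1^{-1/4}/2\qquad\text{for some }x\in[x_1,x_1+\nu h].
\]
On the other hand, $|\partial_x^\nu\Gamma(0,x_1^{1/4})|\le Qx_1^{1/4}$ by \eqref{e.Gamma}. So $\partial_x^\nu\Gamma(0,x)/\nu!$ takes the value $(-1)^{\nu+1}|a|$ on $[x_1,x_1^{1/4}]$. The same argument on the other side of $s(0)$ gives the value $|a|$ at some negative $x$. In all permitted cases we thus find $x_*$ with $\partial_x^\nu\Gamma(0,x_*)=\nu!\,a$.

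By \eqref{e.Gamma}, all derivatives at $(0,x_*)$ with $j<\nu$ are at most $Qx_1^{1/2}$. Therefore the $\nu$-jet of \eqref{e.comp} equals that of $P_2+a(\xi\cdot z)^\nu$ up to $e^{-N^{90}}$. Remove this error by a bump function in $B(\theta_2,2\varrho)$. Do the same for the errors at $\theta_3,\dots,\theta_M$ caused by extending their legs. Then $\theta_2,\dots,\theta_M$ form the required system, of size $2n$.
\end{proof}

\begin{prop}\label{p.5}
Arbitrarily close to $F_0$ there is a map with a single neck, of arbitrarily large size, whose jet is zero.
\end{prop}

\begin{proof}
Start from Proposition \ref{p.4}. Lemma \ref{l.promote} and repeated use of Lemma \ref{l.term} with $\nu=1$ give a single exact neck whose jet has no linear term. Within the tolerance of (N3) we may assume that its Hessian $H$ is invertible.

Choose $\kappa=\pm1$ such that the quadric $Z=\{z:\frac12z\cdot Hz=\kappa\}$ is non-empty. It is symmetric, and it projects onto an open subset of the unit sphere. Since $d\ge2$, no non-zero homogeneous polynomial vanishes on a cofinite subset of $HZ$. So there are disjoint finite symmetric sets $Z_1,\dots,Z_J\subset Z$ such that the $\nu$th powers of the linear forms $Hz$, $z\in Z_\nu$, span all forms of degree $\nu$. For odd $\nu$ they do so with non-negative coefficients. These properties persist under small changes of the vectors $Hz$. Add one further point $z_0\in Z$, and increase $m$ so that it exceeds the total number of points.

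Use Lemma \ref{l.promote} to make the size $\ell=N^2$ of the neck $\theta_*$ very large. Let $\Delta$ have legs of length $\ell^{300}$, and let $\beta=e^{-\ell^2}$. By (M1) and (M2), $\beta^{-2}\Delta(\theta_*+\beta z)$ is $C^1$-close to $\frac12z\cdot Hz$ on bounded sets. So for each chosen $z$ there is a point $\theta_*+\beta(z+o(1))$ at which $\Delta=\kappa\beta^2$ and $\nabla\Delta=\beta(Hz+o(1))$. Subtract $\kappa\beta^2$ on $B(\theta_*,\varrho)$ by a bump function. By Lemma \ref{l.promote}(b), these points now form a system of necks of size $\ell^3$.

For $\nu=1,\dots,J$ in turn, use Lemma \ref{l.term} and the necks coming from $Z_\nu$ to remove the terms of degree $\nu$ from the jet of the neck coming from $z_0$.
\end{proof}

It remains to carry out Step 6. The next proposition contradicts \eqref{e.U}, and so completes the proof of Theorem \ref{t.main}.

\begin{prop}\label{p.6}
$F_0$ is a $C^r$-limit of smooth mode-locked maps.
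\end{prop}

\begin{proof}
By Proposition \ref{p.5} and Lemma \ref{l.promote}, there is a safely $(N_0,m)$-regular $F$ close to $F_0$, with $N_0$ large and $m\le C\log\log N_0$, which has an exact neck of size $N_0^2$ with jet zero and satisfies Lemma \ref{l.promote}(b). We place the neck at $\theta=0$ and put
\[
N=N_0^{20},\quad W=W(N),\quad b=\exp(-N^{1/4}),\quad\gamma=b^{2\sigma+1},\quad\beta=\gamma b^{J+1},\quad\eta=e^{-N^5}.
\]

\medskip\noindent\emph{The target rotation number.}
The function $\tau\mapsto\rho(F[\tau])$ is monotone and increases by one on $[0,1]$. So there is $\tau\in[b^J,2b^J]$ with
\[
\rho(F[\tau+\beta])-\rho(F[\tau-\beta])\le C\beta b^{-J}=C\gamma b .
\]
Lemmas \ref{l.next} and \ref{l.noise} give an $(N,Cm)$-regular map $f=F[\tau+t_*]$ with $\|t_*\|\ll\beta$. We rename $Cm$ as $m$. Good cubes, gates, $q$ and $\eps$ now refer to $f$.

Let $G=F[\tau+\beta]$. Integrating over an invariant measure, we find for each $n$ a point $\theta'$ with $G^{0,n}_{\theta'}(x)-x\le n\rho(G)+1$ for all $x$. Every orbit comes within $c\beta$ of $\theta'$ in $C\beta^{-\sigma}$ steps. From then on the fibre maps of $f$ lie below those of $G$ over the orbit of $\theta'$. Together with the symmetric bound, this gives
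\[
|f^{0,n}_\theta(x)-x-n\rho(f)|\le C\gamma bn+C\beta^{-\sigma}.
\]
By \eqref{e.dio} there is $\rho_*=j_1\omega_1+j_2$, with integers $|j_1|\le\gamma^{-2\sigma}$ and $j_2$, such that $\rho(f)-\rho_*\in[2\gamma,3\gamma]$. Then for all $\theta$ and $x$,
\begin{equation}\label{e.drift}
\gamma n\le f_\theta^{0,n}(x)-x-n\rho_*\le4\gamma n\qquad\text{if }n\ge\beta^{-3\sigma}.
\end{equation}
We shall lock the rotation number at $\rho_*$.

\medskip\noindent\emph{The switches.}
Let $\Delta$ be the mismatch function of $f$ on $B(0,3b)$ defined with the gates of scale $N_0$ and legs of length $N^{12}$. The corresponding function of $F$ is $O(e^{CN_0^2}b^{J+1})$ by flatness, (M1) and (M2). By monotonicity, passing to $f$ increases it by at least $\min(\tau+t_*)$. With (M3) we obtain
\[
b^J/2\le\Delta\le b,\qquad|\partial^\alpha\Delta|\le e^{CN_0^2}b^{J-|\alpha|}\quad(|\alpha|\le J).
\]
Let $\chi$ be a bump function equal to $1$ on $B(0,b)$ and supported in $B(0,2b)$. Since $J=r+1$ and $b=e^{-N_0^5}$, the function $\chi\Delta$ is $C^r$-small. We consider the maps
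\[
f_t=f[\chi(t-\Delta)].
\]
It suffices to find a smooth $t$ with $\|t\|_{C^r}\le e^{-N^5/2}$ for which $f_t$ is mode-locked.

Along a base orbit, a \emph{site} is a visit to a grid cube that meets $B(0,2b)$. A \emph{switch} is a visit to a grid cube contained in $B(0,b/2)$. Sites are more than $N^{13}$ apart, and there is a switch in any $b^{-2\sigma}$ steps. A \emph{gate time} is a time at distance at least $2N^8$ from all sites.

Consider a stretch of good times, and at a site in it take the chains of $f$ with $N^7$ links of length $N$ on either side. By Lemma \ref{l.smooth}(b), their mismatch for $f_t$ is $(1-\chi)\Delta+\chi t$, up to an error much smaller than $\eta$. Suppose that $t=\pm\eta$ at the switches and $t=\eta$ at the other sites. By Lemma \ref{l.junction}, each site lies inside a link. So any two gate times of the stretch which are at least $N$ apart are joined by a chain for $f_t$ of mesh $A=N^9$. If all signs are positive, lifted orbits end in the same lift of $B(U,\eps)$ as for $f$, since the mismatches stay positive when $t$ moves from $\eta$ to $\Delta$. Each negative sign lowers this lift by one.

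\medskip\noindent\emph{The default signs.}
A \emph{marker} is a visit to a grid cube contained in $B(N^{12}\omega,\beta^{4\sigma^2})$. Markers are gate times. The gaps between consecutive markers lie between $\beta^{-3\sigma}$ and some $H=b^{-C}$. For any two markers $n,n'$, the number $(n'-n)\rho_*$ is within $1/10$ of an integer, which we denote by $[(n'-n)\rho_*]$. These integers are therefore additive.

Consider a segment of length $n$ between consecutive markers, all of whose times are good. Lift the gate points $U,U'$ at its ends to $[0,1)$. With all signs positive, $[U-2\eps,U+2\eps]$ is mapped into $[U'-\eps,U'+\eps]+[n\rho_*]+E$ for some $E\in\Z$. By \eqref{e.drift}, $1\le E\le4\gamma n+3$. This is less than the number of switches in the segment. Give the first $E$ switches the sign $-1$, so that the excess $E$ disappears. Both signs then occur among the switches of the segment.

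Give all other points the sign $+1$. This defines $\varsigma:\T^d\to\{\pm1\}$. The points with a given itinerary of grid cubes form a box, and $E$ is constant on it by continuity. So $\varsigma(\theta)$ depends only on the cubes containing $\theta+n\omega$ for $|n|\le H$. Let $q'=\lceil e^{N^3}\rceil$, and let $t_0$ be the convolution of $\eta\varsigma$ with a mollifier of radius $1/q'$. Then $\|t_0\|_{C^r}\le\eta e^{CN^3}$.

Let $D_0$ be the $2/q'$-neighbourhood of the bad cubes and of all faces of the grid. If an orbit avoids $D_0$ for $H$ steps in both directions, then $t_0$ equals the constant $\eta\varsigma$ near its initial point. Call a gate time \emph{clear} if there is no visit to $D_0$ within $3H$ steps.

Along each orbit we now choose lifts $\hat u_n$ of the gate points $U$. Fix a marker $n_*$. At a marker $n$ in a good cube, let $\hat u_n=U+[(n-n_*)\rho_*]$ with $U\in[0,1)$. At any other clear time, take the lift reached under $f_{t_0}$ from the last but one marker. The lifts depend on $n_*$ only through a common integer, and $\hat u_{n'}-\hat u_n=(n'-n)\rho_*+O(H)$. Put $I_n=B(\hat u_n,2\eps)$ and $I_n'=B(\hat u_n,\eps)$. By construction,
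\begin{equation}\label{e.fixed}
f_{t}^{n,n'}(I_n)\subset I'_{n'}
\end{equation}
holds for $t=t_0$ whenever $n$ and $n'\ge n+N$ are clear and there is no visit to $D_0$ between them. Our task is to obtain \eqref{e.fixed} across the visits to $D_0$ as well.

\medskip\noindent\emph{The $d+1$ rounds.}
For $1\le i\le d+1$, let $\cG_i$ be the grid of mesh $1/q'$ shifted by $i/((d+1)q')$ in every coordinate. Let $D_i$ be the union of the cubes of $\cG_i$ that meet $D_{i-1}$. Let $T_i$ be the set of visits of a given orbit to $D_i$. Apply the Diophantine condition to the multiples of $q\omega_l$. It shows that in $W$ steps each coordinate comes within $C/q'$ of $q^{-1}\Z$ at most once. So in $W$ steps, $T_i$ is covered by $m+d$ intervals of length $10N$.

Let $h_1=H^2$ and $h_{i+1}=h_i^{40^{m+d+1}}$. As $m\le C\log\log N$, we have $h_{d+2}\le W^{1/2}$. We split $T_i$ into islands by Lemma \ref{l.islands} with $h=h_i$. We shall construct $t_1,\dots,t_{d+1}$ so that $t_i$ differs from $t_0$ only at times within $h_{i+1}/2$ of $T_i$.

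Suppose that $t_{i-1}$ is given. Consider an island of $T_i$ of size $\ell$, with first and last times $a$ and $a'$. Let $n_-$, $n_1$ and $n_+$ be the first gate times after $a-\ell^{20}$, $a'+2\ell$ and $a'+\ell^{20}$. The intervals $[n_-,n_+]$ of different islands are far apart. On $[n_-,n_+]\setminus[a-\ell,a'+\ell]$ we have $t_{i-1}=\eta\varsigma$. Shift the coordinate at time $n_1$ so that $\hat u_{n_1}=0$, and let
\[
x(\theta)=f_{t_{i-1}}^{n_-,n_1}(\hat u_{n_-}).
\]
This is the displacement caused by the island. Here and below $\theta$ varies while all times, gates and signs are kept fixed. Lemma \ref{l.smooth}(a) applies up to a gate time near $a-\ell$, and at most $5\ell$ steps follow. Hence
\begin{equation}\label{e.x}
|x|<\ell^2,\qquad\|x\|_{C^r}\le e^{C\ell},
\end{equation}
and all of $I_{n_-}$ arrives within $e^{-\ell^{18}}$ of $x$.

For $|j|\le\ell^2$, let $p_j$ be the first switch after $n_1+(j+\ell^2+1)\ell^6$ whose default sign is $+1$ if $j\ge0$, and $-1$ if $j<0$. Then $p_j\le n_1+3\ell^8$. We change $t$ only at these switches. The switch $p_j$ will flip while $x$ crosses the repeller between $j$ and $j+1$.

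Take the chains of $f_{t_0}$ of mesh $A$ and length about $\ell^5$ on either side of $p_j$. Let $z_j(\theta)$ be the value of $t$ at $p_j$ for which their mismatch vanishes. It is the difference between $\Delta$ and a mismatch function with longer legs. Lemma \ref{l.smooth}(b), applied to the $N^{12}$ steps next to $p_j$ with $Q=e^{CA}$, gives
\begin{equation}\label{e.z}
\|z_j\|_{C^r}\le e^{-N^{10}}.
\end{equation}
Put $\eta_1=e^{-\ell^2}$. Say that $p_j$ is \emph{up} if $t-z_j\in[\eta_1^2,b]$ there, and \emph{down} if $t-z_j\in[-b,-\eta_1^2]$. For $t=\eta\varsigma$ this agrees with the default sign. If every $p_j$ is up or down, Lemma \ref{l.junction} shows that $f_t^{n_1,n_+}$ is a chain of mesh $\ell^3$, and
\begin{equation}\label{e.count}
f_t^{n_1,n_+}(I_{n_1})\subset I'_{n_+}+\#\{j<0:p_j\text{ is up}\}-\#\{j\ge0:p_j\text{ is down}\}.
\end{equation}

Fix $j$. For the following three definitions, set $t=z_l-\eta_1$ at $p_l$ for $l<j$, and $t=z_l+\eta_1$ at $p_l$ for $l>j$.
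\begin{itemize}
\item Let $y_j=f_t^{n_1,p_j}$. This is a chain ending at the gate of time $p_j$.
\item Let $s_j(\theta)\in(j,j+1)$ be the point which $y_j$ sends to the point $S$ of that gate. It lies in the arc $B(S,\eps)$ of time $n_1$.
\item Let $z_j^*(\theta)$ be the value of $t$ at $p_j$, near $z_j$, for which the orbit of the point $j$ ends at the point $S$ of the gate of time $n_+$.
\end{itemize}
Apply Lemma \ref{l.smooth}(b), with $Q=e^{C\ell^3}$, to the chains of mesh $A$ and length about $\ell^5$ next to $p_j$ and after $n_1$. This gives
\begin{equation}\label{e.zs}
\|z_j^*-z_j\|_{C^r}\le e^{-\ell^4},\qquad\|s_j\|_{C^r}\le e^{\ell}.
\end{equation}
Let $\psi:\T\to[0,1]$ be a bump function equal to $1$ on the arc $B(S,2\eps)$ of time $n_1$ and supported in $B(S,3\eps)$. Let $\psi_j=\psi$ on $[j,j+1]$ and $\psi_j=0$ elsewhere on $\R$. Define the smooth function
\[
\Theta_j(\theta,x)=\psi_j(x)\big(z_j^*+\eta_1(s_j-x)\big)+(1-\psi_j(x))\big(z_j+\eta_1\sgn(s_j-x)\big).
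\]
By \eqref{e.x}, \eqref{e.z} and \eqref{e.zs},
\begin{equation}\label{e.Theta}
\|\Theta_j(\theta,x(\theta))\|_{C^r}\le2e^{-N^{10}}.
\end{equation}

\begin{claim}\label{c.control}
Let $t=t_{i-1}$ at all times of $[n_-,n_+]$ other than the $p_j$. Then $f_t^{n_-,n_+}(I_{n_-})\subset I'_{n_+}$ in each of the following cases.
\begin{itemize}
\item[(a)] At every $p_j$ we have $t=\Theta_j(\theta,x(\theta))$.
\item[(b)] $f_{t_{i-1}}^{n_-,n_1}(I_{n_-})\subset I'_{n_1}$, and at every $p_j$ the value of $t$ lies between $\eta\varsigma$ and $\Theta_j(\theta,x(\theta))$.
\end{itemize}
\end{claim}

\begin{proof}[Proof of the claim]
In case (b) we have $|x|\le\eps$. So $p_j$ is up for $j\ge0$ and down for $j<0$, and \eqref{e.count} applies.

In case (a), let $x\in[j,j+1]$. The switches other than $p_j$ then have exactly the values used to define $y_j$ and $z_j^*$. By \eqref{e.count}, the orbit of $j$ ends in $I'_{n_+}$ if $p_j$ is up, and the orbit of $j+1$ ends there if $p_j$ is down. Let $x'$ be within $e^{-\ell^{18}}$ of $x$.

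Suppose $\psi(x)<1$. Then $|x-s_j|\ge\eps$. If $x<s_j$, then $p_j$ is up, and $x'$ is not separated from $j$ by a lift of $B(S,\eps)$. So both orbits end in the same lift. If $x>s_j$, then $p_j$ is down and the same holds with $j+1$.

Suppose $\psi(x)=1$. Measure positions after the translation at time $p_j$ from the preimage of the point $S$ of time $n_+$. The orbit of $x'$ is then at
\[
\big(y_j(x')-y_j(j)\big)+\eta_1(s_j-x).
\]
Since $|\log Dy_j|\le C\ell^8$, the first term lies in $[e^{-\ell^9},1-e^{-\ell^9}]$. If $x\le s_j$, it is at most $1-3\eps$, and the second term lies in $[0,\eta_1]$. If $x\ge s_j$, it is at least $3\eps$, and the second term lies in $[-\eta_1,0]$. In both cases the sum lies in $[e^{-\ell^9},1-e^{-\ell^9}]$. The remaining chain has more than $\ell^{16}$ links. By Lemma \ref{l.junction}(a), it maps this whole interval into one lift of $B(U,\eps)$. The interval contains $\eta_1$, which is the position of the orbit of $j$ when $p_j$ is up with $t=z_j^*+\eta_1$. So that lift is $I'_{n_+}$.
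\end{proof}

We now define $t_i$. Let $\chi_i:\T^d\to[0,1]$ be a smooth function which vanishes within $e^{-N^4}/2$ of the faces of $\cG_i$ and equals $1$ at distance at least $e^{-N^4}$ from them. Put
\[
\lambda_i(\theta)=\prod_{|n|\le2h_{i+1}}\chi_i(\theta+n\omega),\qquad\text{so that }\|\lambda_i\|_{C^r}\le e^{CN^4}.
\]
At a point which is the switch $p_j$ of an island on its own orbit, let
\[
t_i=(1-\lambda_i)\,t_{i-1}+\lambda_i\,\Theta_j .
\]
At all other points let $t_i=t_{i-1}$.

A cube of $\cG_i$ outside $D_i$ lies in a single good cube. Hence the cubes of $\cG_i$ visited within $2h_{i+1}$ steps determine whether a point is such a switch. They also determine all times, gates, signs and relative lifts that enter $\Theta_j$. These data are thus locally constant on the support of $\lambda_i$, and $t_i$ is smooth. By \eqref{e.Theta}, and since $t_{i-1}=\pm\eta$ near these switches, $\|t_i-t_{i-1}\|_{C^r}\le\eta e^{CN^4}$. In particular $\|t_{d+1}\|_{C^r}\le e^{-N^5/2}$.

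\medskip\noindent\emph{Conclusion.}
Call a gate time \emph{$i$-free} if it has distance at least $h_{i+1}$ from $T_i$.

\begin{claim}\label{c.rounds}
Let $n$ and $n'\ge n+N$ be $i$-free. Suppose that for some $1\le l\le i$ we have $\lambda_l=1$ at all times of $[n,n']$. Then \eqref{e.fixed} holds with $t=t_i$.
\end{claim}

\begin{proof}[Proof of the claim]
Outside the intervals $[n_-,n_+]$ of the islands of $T_i$ we have $t_i=t_0$, and there is no visit to $D_0$. So it suffices to treat one such interval inside $[n,n']$. If $l=i$, apply Claim \ref{c.control}(a). If $l<i$, note that $n_-$ and $n_1$ are $(i-1)$-free. By induction on $i$, the hypothesis of Claim \ref{c.control}(b) holds.
\end{proof}

Along any orbit there is a sequence of $(d+1)$-free times with gaps between $N$ and $W/2$. By the Diophantine condition, in $W$ steps each coordinate comes within $e^{-N^4}$ of $((d+1)q')^{-1}\Z$ at most once. Each such event concerns only one of the $d+1$ grids $\cG_l$. There are $d$ coordinates, so between two consecutive times of the sequence some $\lambda_l$ is identically one. By Claim \ref{c.rounds} and Lemma \ref{l.trap}, $f_{t_{d+1}}$ is mode-locked.
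\end{proof}

\section{Proof of Theorem \ref{t.families}}

For $\tau_0\in\mathbb Q$, let $\cP(\tau_0)$ be the set of families in $\cP^r$ for which $F^{\tau_0}$ is mode-locked. This set is open. Given any family, Theorem \ref{t.main} provides an arbitrarily $C^r$-small function $v$ on $\T^d\times\T$ such that $F^{\tau_0}+v$ is mode-locked. The family $(F^\tau+v)_{\tau\in\R}$ still satisfies the twist condition and belongs to $\cP(\tau_0)$. So $\cP(\tau_0)$ is dense, and $\bigcap_{\tau_0\in\mathbb Q}\cP(\tau_0)$ is residual.

For a family in this intersection, $\tau\mapsto\rho(F^\tau)$ is constant near every rational parameter. It is continuous and non-decreasing, and it increases by one over each period. Hence it is a devil's staircase. \qed

\end{document}
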